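\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
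\newcommand{\N}{\mathrm{N}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{The main conjecture for complex cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the two-variable Iwasawa main conjecture for every complex cubic field $K$, every odd prime $p$ and every ray class character of $K$ that is odd at the real place. It implies the $p$-part of the Tamagawa number conjecture at $s=0$ for those characters that have no trivial zero at $p$.

The zeta element is made of the elliptic gamma values of Bergeron, Charollois and Garc\'ia. No case of Stark's conjecture is assumed. We prove a quadratic relation between these values, deduce from it a Frobenius congruence, and so obtain an Euler system of units in the ray class fields of $K$.
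\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Elliptic units do more than generate the class fields of an imaginary quadratic field. Their logarithms are derivatives of $L$-functions, and they form an Euler system. These two facts let one read the size of ideal class groups from $L$-values, one character at a time. The precise statement is the main conjecture of Iwasawa theory, proved in that setting by Rubin \cite{Ru91}.

Let now $K\subset\C$ be a complex cubic field, and write $K(\ff)$ for its narrow ray class field modulo $\ff$. Bergeron, Charollois and Garc\'ia \cite{BCG} proposed that the role of the theta function is played here by the elliptic gamma function
\[
\Gamma(z,\tau,\sigma)=\prod_{j,k\ge0}\frac{1-e^{2\pi i((j+1)\tau+(k+1)\sigma-z)}}{1-e^{2\pi i(j\tau+k\sigma+z)}} .
\]
From its values at points of $K^3$ they formed complex numbers $\mathbf\Gamma_{\fa,h}(\ff\fb^{-1})$. They proved a limit formula for the modulus of these numbers and conjectured that they are units in $K(\ff)$. In this article we use them to prove the analogue of Rubin's theorem for $K$.

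Fix an odd prime $p$ and an isomorphism $\C\simeq\overline\Q_p$. Let $\chi$ be a finite order character of $G_K=\Gal(\overline K/K)$ that is \emph{odd}, meaning non-trivial on complex conjugation at the real place. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$ containing its values. The compositum $K_\infty$ of the $\Z_p$-extensions of $K$ has Galois group $G\simeq\Z_p^2$. Put $\Lambda=\cO[[G]]$ and define $\Psi:G_K\to\Lambda^\times$ by $\Psi(g)=\chi(g)[g]$. Let $\Sigma$ consist of the archimedean places, the places above $p$ and those where $\chi$ ramifies, and set
\[
\bT=\Lambda(\Psi^{-1})(1),\qquad \bH^i=H^i(\cO_{K,\Sigma},\bT).
\]
Thus $\bH^1$ is an Iwasawa module of units and, up to local terms, $\bH^2$ is an Iwasawa module of ideal classes.

A continuous character $\psi$ of $G$ specialises $\bT$ to $T_\theta=\cO(\theta^{-1})(1)$, where $\theta=\chi\psi$ and $\cO$ is enlarged if necessary. Put $V_\theta=T_\theta\otimes_\cO\overline\Q_p$. If $\theta$ has finite order and cuts out the field $F\subset\C$, then Kummer theory identifies $H^1(\cO_{K,\Sigma},V_\theta)$ with the $\theta$-eigenspace of $\cO_{F,\Sigma}^\times\otimes\C$. We denote by $\reg$ the linear form that $\log|\cdot|$ induces on it, and by $L_\Sigma(\theta,s)$ the Hecke $L$-function without its Euler factors in $\Sigma$.

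\begin{thmA}
The $\Lambda$-module $\bH^1$ is torsion-free of rank one and $\bH^2$ is torsion. The reflexive hull $\widetilde\bH^1$ of $\bH^1$ contains a unique element $\bz$ whose specialisation at every $\theta=\chi\psi$ of finite order lies in $\cO_F^\times\otimes\C$ and satisfies
\[
\reg\bz(\theta)=L'_\Sigma(\theta^{-1},0).
\]
We have
\[
\ch_\Lambda\big(\widetilde\bH^1/\Lambda\bz\big)=\ch_\Lambda(\bH^2).
\]
\end{thmA}

There is no condition on the splitting of $p$ in $K$, on the order of $\chi$ or on its reduction modulo $p$. The modules $\bH^1$ and $\widetilde\bH^1$ agree near every $\theta$ other than the cyclotomic character, so $\bz(\theta)$ is defined for such $\theta$. We define the index of $\cO\bz(\theta)$ in $H^1(\cO_{K,\Sigma},T_\theta)$ as the index of $\cO p^a\bz(\theta)$ divided by $[\cO:p^a\cO]$, for $a$ large.

\begin{corB}
Let $\theta=\chi\psi$ be different from the cyclotomic character. Then $\bz(\theta)\ne0$ if and only if $H^2(\cO_{K,\Sigma},T_\theta)$ is finite, and in that case
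\[
\#H^2(\cO_{K,\Sigma},T_\theta)=\big[H^1(\cO_{K,\Sigma},T_\theta):\cO\bz(\theta)\big].
\]
\end{corB}

Suppose that $\theta$ has finite order and is non-trivial on the decomposition group of each prime above $p$. The corollary is then the $p$-part of the Tamagawa number conjecture of Bloch and Kato \cite{BK} for $L(\theta^{-1},s)$ at $s=0$. If moreover $p\nmid[F:K]$, it reads
\[
\#(\mathrm{Cl}_F\otimes\cO)^\theta=\big[(\cO_F^\times\otimes\cO)^\theta:\cO\bz(\theta)\big].
\]

\medskip
\noindent{\it Example.} Let $K=\Q(\eta)$ with $\eta^3=\eta+1$, the field of discriminant $-23$. The element $\eta^{15}-1$ generates a prime $\ff$ of norm $61$. The extension $K(\ff)/K$ is cyclic of degree $4$ and its two faithful characters are odd. They ramify at only one prime above $61$, so they do not come from Dirichlet characters. Their inductions to $\Q$ are irreducible of dimension three and have non-rational traces. The class number formula only controls the product of the two $L$-functions, whereas Theorem A applies to each of them.

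\medskip

Most of the proof is the construction of an Euler system. We view the elliptic gamma values as multipliers, at fixed points, of cocycles for a group of affine maps of $\C$ generated by an ideal $L$ and a unit $\eta$. A trace formula gives a quadratic relation between the multipliers for $\eta$ and those for $\eta^2$ (Proposition \ref{P:quad}). Modulo a prime dividing $1-\eta$, this relation forces the multipliers to be polynomials of small degree along a cyclic subgroup of $K/L$. Integrality and a Frobenius congruence both follow, and with them a reciprocity law (Theorems \ref{T:rec} and \ref{T:ES}). This establishes a smoothed form of the conjecture of \cite{BCG}; we do not keep track of the roots of unity in its exact statement. The rest follows the classical pattern of Rubin's divisibility and the class number formula, with an extra argument for the local terms at $p$. Even characters, whose $L$-functions vanish to order two, are not treated.

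Main conjectures have long been deduced from the conjectural existence of Stark units; see \cite{Ru92,Bu}, and \cite{BB} for an equivariant result for $p>3$. For complex cubic fields, Zhang \cite{Zh} recently proved Stark's conjecture and a cyclotomic main conjecture for extensions contained in $K\Q^{\mathrm{ab}}$, by reduction to cyclotomic and elliptic units. That reduction does not apply to the characters in the example. The cocycle properties of the elliptic gamma function go back to \cite{FV,FHRZ}; see also \cite{Mo,Gr}.

We owe to Radchenko and Wheeler \cite{RW} the idea of studying Stark numbers through polynomial relations on the fixed points of a unit, and of extracting valuation bounds from them. They proved algebraicity over real quadratic fields in this way. For later work on those fields see \cite{GRW} and the account in \cite[\S1]{Zh}. Their relation computes a Fourier transform explicitly, while ours only bounds its square. It can be seen as a finite counterpart of the inversion formula of Spiridonov and Warnaar \cite{SW}.

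\section{Values of gamma cocycles}

In this section we attach a complex number to a pair of divisors on $K/L$. We introduce the relevant cocycles in \S\ref{S:coc}, evaluate them in \S\ref{S:pair}, and compare the result with the numbers of \cite{BCG} in \S\ref{S:BCG}.

\subsection{Gamma cocycles}\label{S:coc}

Write $\lambda\mapsto\lambda_\R$ for the real embedding of $K$. The group $U$ of units with $u_\R>0$ is infinite cyclic, and we let $\eta_0$ be its generator with $\eta_{0,\R}>1$. The letter $\eta$ always denotes a positive power of $\eta_0$, so that $|\eta|<1<\eta_\R$. Let $L$ be a fractional ideal and let $\Fix(\eta)\simeq\cO_K/(1-\eta)$ be the group of fixed points of $\eta$ in $K/L$. Let $W=L\rtimes\eta^\Z$ be the group of affine maps $g(z)=\eta^kz+\mu$ with $k\in\Z$ and $\mu\in L$. We write $dg=\eta^k$ for the linear part.

A \emph{divisor} is a finitely supported function $D:K/L\to\Z$, which we also regard as a function on $K$. It is \emph{principal} if $\sum D(x)=0$ and $\sum D(x)x=0$ in $K/L$. For $S,S':K\to\Z$ we write $S\sim S'$ if $S-S'$ has finite support in every bounded subset of $\C$. By Weierstrass's theorem, this says that $S-S'$ is the divisor of a meromorphic function on $\C$. Put $D^+=D\cdot1_{\lambda_\R>0}$. If $D$ is $\eta$-invariant, then $D^+\circ g\sim D^+$ for all $g\in W$.

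Since $K\cap\R=\Q$, the kernel $L_0$ of any surjection $a:L\to\Z$ is a lattice in $\C$. The extension of $a$ to $K\otimes\R=\C\times\R$ is therefore non-zero at $(0,1)$. We call $a$ \emph{positive} if it is positive there, and then $D^+\sim D\cdot 1_{a>0}$. We write $L=L_0\oplus\Z\sigma$ with $a(\sigma)=1$.

\begin{definition}
Let $D$ be an $\eta$-invariant divisor. A \emph{$D$-cocycle} is a family $(J_g)_{g\in W}$ of non-zero meromorphic functions on $\C$ such that
\[
J_{gh}=(J_g\circ h)\,J_h\qquad\text{and}\qquad\dv J_g=S\circ g-S
\]
for some $S\sim D^+$.
\end{definition}

The function $S$ is determined by $J$, because $L$ is dense in $\C$.

\begin{lemma}\label{L:exist}
If $D$ is principal and $\eta$-invariant, a $D$-cocycle exists. It is unique up to a coboundary $(f\circ g)/f$ and a character $W\to\C^\times$.
\end{lemma}

\begin{proof}
Consider first a cocycle $J$ of $L$ with values in nowhere vanishing entire functions. Its restriction to $L_0$ defines a line bundle on $\C/L_0$ which is invariant under translation by $\sigma$. As $\sigma$ has infinite order, the bundle has degree zero. After multiplying by a coboundary, $J$ is thus constant on $L_0$. Then $J_\sigma$ is $L_0$-periodic, so it is constant too. If $J$ extends to $W$, the logarithmic derivative of $J_\eta$ is now periodic. Hence $J_\eta$ is a multiple of some $e^{cz}$, and the coboundary of $e^{cz/(\eta-1)}$ removes this exponential. This proves uniqueness.

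For existence, take $a$ positive and lift $D$ to a finite formal sum $\widetilde D$ of elements of $K$ with degree $0$ and sum $0$. Let $\Phi$ be an elliptic function for $L_0$ with divisor $\widetilde D$. Define a cocycle of $L$ by
\begin{equation}\label{E:J0}
J^0_\mu=1\quad(\mu\in L_0),\qquad J^0_\sigma=\Phi .
\end{equation}
Its divisor comes from the $L_0$-periodic function $S=\sum_{j\ge1}(\widetilde D+j\sigma)$, where $\widetilde D+j\sigma$ denotes a translate, and $S\sim D^+$. Since $S\circ\eta\sim S$, the first paragraph provides a function $f$ with divisor $S\circ\eta-S$ and a character $\kappa$ of $L$ such that
\begin{equation}\label{E:ext}
J^0_{\eta\mu}(\eta z)f(z)=\kappa(\mu)f(z+\mu)J^0_\mu(z).
\end{equation}
Choose a character $\xi$ of $L$ with $\xi((1-\eta)\mu)=\kappa(\mu)$. Then $J_\mu=\xi(\mu)J^0_\mu$ and $J_\eta=f$ define a $D$-cocycle.
\end{proof}

\subsection{A pairing on divisors}\label{S:pair}

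Let $J$ be a $D$-cocycle. For $g\in W$ and $\lambda\in K$ put
\[
j(g,\lambda)=(\text{leading Laurent coefficient of $J_g$ at $\lambda$})\cdot(dg)^{-S(g\lambda)} .
\]
The chain rule gives $j(gh,\lambda)=j(g,h\lambda)j(h,\lambda)$. Suppose that $x\in\Fix(\eta^k)$, with $k\ge1$. Lift $x$ to $\lambda\in K$, and let $g\in W$ be the element with $dg=\eta^k$ that fixes $\lambda$. The \emph{multiplier}
\[
E_k(x)=j(g,\lambda)=J_g(\lambda)\,\eta^{-kS(\lambda)}\in\C^\times
\]
depends only on the $\eta$-orbit of $x$ and on $J$ modulo coboundaries. It satisfies $E_{nk}(x)=E_k(x)^n$. For an orbit $O$ of length $k$ we write $E(O)=E_k(x)$, with $x\in O$.

\begin{definition}
Let $D$ and $D'=\sum_O n_O\cdot O$ be principal $\eta$-invariant divisors. We set
\[
\langle D,D'\rangle_{L,\eta}=\prod_O E(O)^{n_O}\in\C^\times .
\]
\end{definition}

This does not depend on $J$. Indeed, the element $g$ attached to $O$ has image $(k,(1-\eta)\sum_{i<k}\eta^i\lambda)$ in $W^{\mathrm{ab}}=\Z\times L/(1-\eta)L$. These images, weighted by $n_O$, add up to zero because $D'$ is principal.

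The pairing is biadditive. By transport of structure it is unchanged if both divisors are translated by an element of $\Fix(\eta)$, or if $L$, $D$ and $D'$ are multiplied by an element $\alpha\in K$ with $\alpha_\R>0$.

Now let $L\subset L'$ be fractional ideals and let $\eta$ be a power of $\eta'$, so that $W$ has finite index in the group $W'$ attached to $(L',\eta')$. Let $w_i$ be representatives of $W\backslash W'$ and let $\pi:K/L\to K/L'$ be the projection. Put $\Tr D=\sum_iD\circ w_i$. When $\eta=\eta'$ this is the image of $D$ under $\pi$.

\begin{lemma}[Distribution relation]\label{L:dist}
Let $D$ be principal and $\eta$-invariant on $K/L$, and let $D'$ be principal and $\eta'$-invariant on $K/L'$. Then
\[
\langle\Tr D,D'\rangle_{L',\eta'}=\langle D,\pi^*D'\rangle_{L,\eta}.
\]
\end{lemma}

\begin{proof}
Both $\Tr D$ and $\pi^*D'$ are principal. For $g\in W'$ write $w_ig=g_iw_{ig}$ with $g_i\in W$. The corestriction $J'_g=\prod_iJ_{g_i}\circ w_{ig}$ is a $\Tr D$-cocycle, with $S'=\sum_iS\circ w_i$. If $g\lambda=\lambda$, then
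$j'(g,\lambda)=\prod_ij(g_i,w_{ig}\lambda)$, the powers of the $dw_i$ cancelling. A cycle of length $e$ of the permutation $i\mapsto ig$ contributes $j(w_ig^ew_i^{-1},w_i\lambda)$. If $g$ generates the stabiliser of $\lambda$ in $W'$, the cycles correspond to the $W$-orbits in $W'\lambda$, and $w_ig^ew_i^{-1}$ generates the stabiliser of $w_i\lambda$ in $W$. So $E'(O')$ is the product of the $E(O)$ over the orbits $O\subset\pi^{-1}(O')$.
\end{proof}

\subsection{Relation with the elliptic gamma function}\label{S:BCG}

Let $\fa$ be an ideal whose norm $N$ is an odd prime. The divisor
\[
\Delta_\fa=\sum_{t\in\fa^{-1}L/L}[t]-N[0]
\]
is principal and $U$-invariant. Let $\ff$ be prime to $N$ and such that $-1$ is not congruent to an element of $U$ modulo $\ff$. Let $\fb$ be an integral ideal prime to $\ff$. Take $L=\ff\fb^{-1}$ and let $\eta$ generate the stabiliser of $1\in K/L$ in $U$. The limit formula \cite[Theorem 3.2]{BCG} states that
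\begin{equation}\label{E:KLF}
\log|\mathbf\Gamma_{\fa,h}(\ff\fb^{-1})|^2=\zeta'_\ff(\fa\fb,0)-N\zeta'_\ff(\fb,0),
\end{equation}
where $\zeta_\ff(\fb,s)$ is the partial zeta function of the narrow ray class of $\fb$.

\begin{proposition}\label{P:BCG}
For any $\Delta_\fa$-cocycle, $E_1(1)/E_1(-1)=\mathbf\Gamma_{\fa,h}(L)^{\pm2}$ up to a root of unity. The sign does not depend on $\fa$, $\fb$, $\ff$ or $h$.
\end{proposition}

\begin{proof}
We recall the data of \cite[\S2.2]{BCG}, where $\eta$ is denoted by $\varepsilon^{-1}$. They are a surjection $a:L\to\Z$, the form $b=a\circ\eta$, a generator $\gamma$ of $\ker a\cap\ker b$ with $\fa^{-1}L=L+\Z\gamma/N$, and an element $h\in\Q\gamma$ congruent to $1$ modulo $L$. Whether $a$ is positive is decided by an orientation condition, in the same way for all the data. Put
\[
\rho(X)=\frac{1-X^N}{(1-X)^N},\qquad\rho_\delta(z)=\rho\big(e^{2\pi i(\delta-z)/\gamma}\big)\quad(\delta\in L/\Z\gamma).
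\]
Since $N$ is odd, $\rho(1/X)=\rho(X)$ and $\rho(X)\rho(-X)=\rho(X^2)$. The definition of \cite{BCG} then reads $\mathbf\Gamma_{\fa,h}(L)=Y(h)$, where
\[
Y=\prod_\delta\rho_\delta^{\,1_{a(\delta)>0}-1_{b(\delta)>0}} .
\]
The number $Y(h)Y(-h)$ is a root of unity, by the remark that follows the proof of the limit formula in \cite[\S4.2]{BCG}.

Define a cocycle of $L$ by $J^a_\mu=\prod_\delta\rho_\delta^{\,1_{a(\delta+\mu)>0}-1_{a(\delta)>0}}$, and define $J^b$ likewise. Then $Y(z+\mu)/Y(z)=J^a_\mu(z)/J^b_\mu(z)$. Each $J^a_\mu$ is a product of translates of the elliptic function $\Theta_a=\prod_{a(\delta)=0}\rho_\delta$ or of its inverse. The functions $\Theta_a(\eta z)$ and $\Theta_b(z)$ have the same periods and the same divisor. Each equals its norm under multiplication by $2$, so their constant ratio $C$ satisfies $C^4=C$.

It follows that \eqref{E:ext} holds with $J^0=J^a$, $f=1/Y$ and $\kappa^3=1$. We obtain a cocycle of $W$, with $\xi$ of finite order. It is a $\Delta_\fa$-cocycle if $a$ is positive and a $(-\Delta_\fa)$-cocycle otherwise. As $a((1-\eta)h)=0$, its multipliers at $\pm1$ are $Y(\pm h)^{-1}$ up to roots of unity. Finally, a character of $W$ has finite order on $L$, so it changes $E_1(1)/E_1(-1)$ only by a root of unity.
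\end{proof}

\section{A quadratic relation}

We keep the notation of \S\S\ref{S:coc}--\ref{S:pair}. The following identity is the analytic input to the reciprocity law.

\begin{proposition}\label{P:quad}
Let $A$ and $B$ be effective $\eta$-invariant divisors of degree two with the same sum. Let $E_k$ be the multipliers of a $D$-cocycle, where $D=A-B$. Fix $s\in\Fix(\eta)$, and put $\iota(x)=s-x$ and $n=B+B\circ\iota$.
\begin{enumerate}
\item If $D\circ\iota\ne D$, then
\[
\frac1{1-\eta}\sum_{\eta x=x}\eta^{-n(x)}E_1(x)E_1(s-x)=\frac1{1+\eta}\sum_{\eta x=s-x}(-\eta)^{-n(x)}E_2(x),
\]
where both sums are over $x\in K/L$.
\item If $D\circ\iota=D$, then $x\mapsto\eta^{D(x)}E_1(x)E_1(s-x)$ is a constant multiple of a character of $\Fix(\eta)$.
\end{enumerate}
\end{proposition}

We will show that both sides of (1) compute the same trace.

\subsection{A trace formula}

Let $g_0$ be an affine map with coefficients in $K$ and linear part $\omega=\pm\eta$. Let $(F_g)$ be a cocycle of meromorphic functions on the group generated by $L$ and $g_0$. Assume that $\dv F_g=R\circ g-R$, where
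\begin{equation}\label{E:step}
R\sim P\cdot1_{\lambda_\R>0}+Q\cdot1_{\lambda_\R\le0}
\end{equation}
with $P$ and $Q$ effective divisors. Let $M$ be the space of meromorphic functions $f$ on $\C$ with $\dv f+R\ge0$. The group acts on $M$ by $f|g=F_g\cdot(f\circ g)$, so $g_0$ acts on $H^i(L,M)$. We denote generalised eigenspaces by a subscript, and the fixed point of $g\in Lg_0$ by $\lambda_g$. The map $g\mapsto\lambda_g$ identifies the $L$-conjugacy classes in $Lg_0$ with the fixed points of $g_0$ on $K/L$.

\begin{lemma}\label{L:trace}
For $\alpha\neq0$ the spaces $H^i(L,M)_\alpha$ are finite dimensional, and
\[
\frac{\sgn(1-\omega_\R)}{1-\omega}\sum_gF_g(\lambda_g)\,\omega^{-R(\lambda_g)}=\sum_{\alpha\ne0}\alpha\sum_i(-1)^i\dim H^i(L,M)_\alpha .
\]
Here $g$ runs over the $L$-conjugacy classes in $Lg_0$, and the right hand side converges absolutely.
\end{lemma}

\begin{proof}
After changing $F$ by a coboundary we may assume equality in \eqref{E:step}. The Koszul resolution computes $H^*(L,M)$ by a complex with terms $C^i=M^{\binom3i}$. The action of $g_0$ lifts to a chain map given by matrices $\cL_i$ with entries in $\Z[Lg_0]$, which do not depend on the module.

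In the alternating sum of the diagonal entries of the $\cL_i$, every conjugacy class has total coefficient $\sgn(1-\omega_\R)$. To see this, replace $M$ by a character of $L/(1-\omega)L$ on which $g_0$ acts trivially. The Lefschetz number is $0$ for a non-trivial character and $\N_{K/\Q}(1-\omega)$ for the trivial one. Fourier inversion gives the claim.

Only finitely many $g$ occur in the $\cL_i$. Choose $r$ so large that each of them satisfies $|gz|\le\max(|z|,r)-1$ for all $z\in\C$, and
\begin{equation}\label{E:out}
|(g\lambda)_\R|>|\lambda_\R|\quad\text{and}\quad R(g\lambda)=R(\lambda)\qquad\text{whenever }|\lambda_\R|>r .
\end{equation}
We also arrange that $R$ vanishes on the circle $|z|=r$. For $w\ge r$ let $\Pi_w$ be the product of the $(z-\lambda)^{R(\lambda)}$ over $|\lambda|<r$, $|\lambda_\R|\le w$. Let $\mathcal H_w$ be the Hilbert space of functions $u/\Pi_w$, with $u$ holomorphic and square integrable on $|z|<r$.

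In terms of $u$, the operator $f\mapsto f|g$ is composition with $g$ followed by multiplication by $F_g\Pi_w/(\Pi_w\circ g)$. By \eqref{E:out} this weight is holomorphic on the closed disc, and $g$ maps the closed disc into its interior. Such an operator is of trace class, and its trace is the value of the weight at the fixed point divided by $1-\omega$ \cite{AB,Rue}. Here that is $F_g(\lambda_g)\omega^{-R(\lambda_g)}/(1-\omega)$. The left hand side of the lemma is therefore the alternating sum of the traces of the $\cL_i$ on powers of $\mathcal H_r$.

It remains to compare eigenspaces. Fix $\alpha\ne0$. If $f$ is meromorphic on a disc of radius $r'\ge r$ and satisfies $\dv f+R\ge0$ there, then the same holds for $\cL_if$ on the disc of radius $r'+1$. So generalised $\alpha$-eigenvectors with entries in $\mathcal H_w$ extend to elements of $C^i$. Conversely, let $V\subset C^i$ be finite dimensional with $\cL_iV=V$. If an element of $V$ had a pole $\lambda$ in the disc with $|\lambda_\R|>r$, then by \eqref{E:out} another would have a pole in the disc with larger $|\lambda_\R|$. There are only finitely many such poles, so $V$ has entries in $\mathcal H_r$. Hence $C^i_\alpha$ is the generalised eigenspace of $\cL_i$ on the Hilbert space, for every $w$.

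Moreover $\cL_i-\alpha$ is bijective on $C^i/C^i_\alpha$. Injectivity is clear. Any $f\in C^i$ has entries in some $\mathcal H_w$, where Fredholm theory gives $f=f_0+(\cL_i-\alpha)f_1$ with $f_0\in C^i_\alpha$. This equation then extends $f_1$ to an element of $C^i$. So $H^i(L,M)_\alpha$ is the cohomology of $C^\bullet_\alpha$. The lemma follows from Lidskii's theorem that the trace is the sum of the eigenvalues.
\end{proof}

\subsection{Proof of Proposition \ref{P:quad}}

Lift $s$ to $K$. The reflection $\iota(z)=s-z$ normalises $W$, and we put $g^*=\iota g\iota$. Define a cocycle on $W\rtimes\langle\iota\rangle$ by
\[
F_g=J_g\cdot(J_{g^*}\circ\iota)\quad(g\in W),\qquad F_\iota=1 .
\]
If $D\circ\iota=D$, then $S+S\circ\iota-D\sim0$, so the restriction of $F$ to $W$ is a $0$-cocycle. Its multipliers are $\eta^{D(x)}E_1(x)E_1(s-x)$, and (2) follows from Lemma \ref{L:exist}.

Assume now that $D\circ\iota\ne D$. Choose lifts $\widetilde A$ and $\widetilde B$ with the same sum. By Lemma \ref{L:exist} we may assume that on $L$ the cocycle $J$ is a character times the cocycle \eqref{E:J0}, with $\dv\Phi=\widetilde A-\widetilde B$. The character cancels in $F|_L$. We have
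\[
S+B=\sum_{j\ge1}(\widetilde A+j\sigma)+\sum_{j\le0}(\widetilde B+j\sigma).
\]
Put $R=S+S\circ\iota+n$. This function is non-negative and $L_0$-periodic, and it satisfies \eqref{E:step} with $P=A+B\circ\iota$ and $Q=B+A\circ\iota$. Let $M$ be the associated module.

We apply Lemma \ref{L:trace} to $g_0=\eta$ and to $g_0=\iota\eta$. If $g\in L\eta$ fixes a lift $\lambda$ of $x$, its term is $\eta^{-n(x)}E_1(x)E_1(s-x)$. If instead $\iota g$ fixes $\lambda$, then so does $g^*g$, and
\[
F_{\iota g}(\lambda)=j(g^*,g\lambda)\,j(g,\lambda)\,(-\eta)^{S(\lambda)+S(\iota\lambda)} .
\]
Its term is thus $(-\eta)^{-n(x)}E_2(x)$. The signs $\sgn(1-\omega_\R)$ in the two cases are opposite. So it is enough to prove that $\iota$ acts by $-1$ on $H^*(L,M)$, that is, that $H^*(L\rtimes\langle\iota\rangle,M)=0$.

Let $\mathcal F$ be the sheaf of meromorphic functions with $\dv f+R\ge0$. Its quotient by the structure sheaf is a direct sum of skyscraper sheaves, so $\mathcal F$ is acyclic on $\C$. Hence $H^*(L_0,M)=H^*(\C/L_0,\mathcal F)$. On $\C/L_0$ the sheaf $\mathcal F$ is an increasing union of line bundles of unbounded degree. This cohomology is therefore concentrated in degree $0$, where it is the space $M_0$ of elliptic functions in $M$.

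The quotient of $L\rtimes\langle\iota\rangle$ by $L_0$ is the free product of the groups of order two generated by $\iota$ and by $\iota'(z)=s-\sigma-z$. By the Mayer--Vietoris sequence, we must show that
\begin{equation}\label{E:sum}
M_0=M_0^{\iota}\oplus M_0^{\iota'} .
\end{equation}
If $f\ne0$ lay in both subspaces, then $\dv f+R$ would be $L$-periodic. This would force $P=Q$, that is, $D\circ\iota=D$.

To see that the sum is everything we count dimensions. Since $F_{\iota'}=\Phi/(\Phi\circ\iota')$, a function $f$ is fixed by $\iota'$ exactly when $(f/\Phi)\circ\iota'=f/\Phi$. For $k\ge1$ consider the divisor of degree $4k$ on $\C/L_0$
\[
X=\sum_{j=1}^k(\widetilde A+j\sigma)+\sum_{j=1-k}^0(\widetilde B+j\sigma),
\]
and let $X'$ be its translate by $-\sigma$, so that $\iota'X'=\iota X$. The quotient of $\C/L_0$ by either reflection is a projective line. So the $\iota$-symmetric functions with poles bounded by $X+\iota X$ form a space of dimension $4k+1$. The same is true of $\Phi$ times the $\iota'$-symmetric functions with poles bounded by $X'+\iota X$. Both spaces consist of functions with poles bounded by $X+\iota X+(\widetilde B-k\sigma)$, and these form a space of dimension $8k+2$. As $k$ grows the latter spaces exhaust $M_0$. This proves \eqref{E:sum}. \qed

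\section{A reciprocity law}

For an ideal $\fb$ let $\sigma_\fb$ be its Artin symbol, normalised so that prime ideals correspond to arithmetic Frobenius elements. In this section we prove the following theorem and then use it to construct an Euler system.

\begin{theorem}\label{T:rec}
Let $D$ be a principal divisor supported on $\Fix(\eta)$, and let $D'$ be principal and $\eta$-invariant. Let $\fm$ be an integral ideal that kills their supports. For $\fb$ integral and prime to $\fm$, let $u(\fb)$ be the pairing of the images of $D$ and $D'$ in $K/\fb^{-1}L$. Then $\langle D,D'\rangle_{L,\eta}$ belongs to $K(\fm)$ and
\[
\sigma_\fb\langle D,D'\rangle_{L,\eta}=u(\fb).
\]
\end{theorem}

Until \S\ref{S:ES}, $p$ denotes an auxiliary odd prime unramified in $K$, and $\fp$ a prime of degree one above it. We let $v$ be the valuation of $\C$ coming from \emph{any} isomorphism $\C\simeq\C_p$ that induces $\fp$ on $K$, with $v(p)=1$. A bar denotes reduction modulo the maximal ideal of $v$.

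\subsection{Polynomials of small degree}

\begin{lemma}\label{L:fourier}
Let $X$ be a finite abelian group whose $p$-Sylow subgroup is cyclic of order $p^e>1$, and let $C$ be its subgroup of order $p$. Let $f:X\to\C$ satisfy $v(f)\ge0$ and
\[
v\Big(\sum_xf(x)\xi(x)\Big)\ge e/2
\]
for every character $\xi$ of $X$. Then on each coset of $C\simeq\mathbf F_p$ the function $\bar f$ is a polynomial of degree at most $(p-1)/2$.
\end{lemma}

\begin{proof}
Fourier inversion on the prime-to-$p$ part reduces us to $X=\Z/p^e\Z$. Put $P(T)=\sum_{0\le j<p^e}f(j)T^j$ and $d=(p-1)p^{e-1}$, and let $\zeta$ be a root of unity of order $p^e$. For $i<p^e$ we have
\[
\sum_{j=1}^iv(1-\zeta^j)=\frac1d\sum_{j=1}^ip^{v(j)}\le\frac{ei}{d}.
\]
So the denominators in the divided difference
\[
\sum_{i=0}^w\frac{P(\zeta^i)}{\prod_{0\le j\le w,\ j\ne i}(\zeta^i-\zeta^j)}
\]
have valuation at most $ew/d$, and this sum reduces to zero if $w<d/2$. On the other hand it reduces to the $w$-th Taylor coefficient of $\bar P$ at $1$. Hence $\bar P$ is divisible by $(T-1)^{d/2}=(T^{p^{e-1}}-1)^{(p-1)/2}$. In the group ring it is therefore killed by $(T^{p^{e-1}}-1)^{(p+1)/2}$. This says that the difference of order $(p+1)/2$ of $\bar f$ along $C$ vanishes.
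\end{proof}

We call $\eta$ \emph{admissible} if $\fp$ is the only prime above $p$ that divides $1-\eta$, and it does divide it. The $p$-Sylow subgroup of $\Fix(\eta)$ is then cyclic of order $p^{v(1-\eta)}$, and its subgroup of order $p$ is $C=\fp^{-1}L/L$.

\begin{lemma}\label{L:poly}
Let $\eta$ be admissible and let $D$ and $E_k$ be as in Proposition \ref{P:quad}. Suppose that $v(E_2)\ge0$ on $\Fix(\eta^2)$. Then on each coset of $C$ in $\Fix(\eta)$ the function $\overline{E_1}$ is a polynomial of degree at most $(p-1)/2$.
\end{lemma}

\begin{proof}
We have $v(E_1)\ge0$ and $v(1+\eta)=0$, and every power of $\eta$ is congruent to $1$ modulo $1-\eta$. In both cases of Proposition \ref{P:quad} we get
\[
v\Big(\sum_{x\in\Fix(\eta)}E_1(x)E_1(s-x)\Big)\ge v(1-\eta).
\]
The Fourier transform of this sum in $s$ is the square of the Fourier transform of $E_1$. So Lemma \ref{L:fourier} applies.
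\end{proof}

\subsection{Valuations of the multipliers}

\begin{proposition}\label{P:unit}
Suppose that $\eta$ is admissible and congruent to $1$ modulo $2$. Then $v\langle D,D'\rangle_{L,\eta^2}=0$ for all principal divisors $D$ and $D'$ supported on $\Fix(\eta^2)$. Equivalently, $v(E_2)$ is constant on $\Fix(\eta^2)$ for every such $D$.
\end{proposition}

\begin{proof}
Principal divisors have finite index among the divisors of degree zero on $\Fix(\eta^2)$, and the pairing is translation invariant. So there is a real function $\varphi_L$ on $\Fix(\eta^2)$, unique if its mean is zero, such that
\[
v\langle D,D'\rangle_{L,\eta^2}=\sum_{y,x}D(y)D'(x)\varphi_L(x-y).
\]
It is $\eta$-invariant. If $L'\supset L$ is a fractional ideal with $L'/L\subset\Fix(\eta^2)$, then Lemma \ref{L:dist} gives
\begin{equation}\label{E:phi}
\varphi_{L'}(\pi x)=\sum_{y\in L'/L}\varphi_L(x+y)+\text{constant}\qquad(x\in\Fix(\eta^2)).
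\end{equation}

Let $t\in K/L$ be a point of order two, so that $\eta t=t$. Put $\delta(x)=\varphi_L(x+t)-\varphi_L(x)$. Then $\delta(x+t)=-\delta(x)$, so the maximum $\mu\ge0$ of $\delta$ is the opposite of its minimum. There are finitely many pairs $(L,t)$ up to scaling, and we choose one for which $\mu$ is largest.

Let $x_0$ be any point with $\delta(x_0)=-\mu$. Consider the $\eta$-invariant divisor
\[
D=[t-x_0]+[t-\eta x_0]-[-x_0]-[-\eta x_0].
\]
After multiplying a $D$-cocycle by a character, we have on $\Fix(\eta^2)$
\[
v(E_2(x))=\delta(x+x_0)+\delta(x+\eta x_0)+2\mu\ge0 .
\]
For $x\in\Fix(\eta)$ the two values of $\delta$ agree, and so $v(E_1(x))=\delta(x+x_0)+\mu$. By Lemma \ref{L:poly}, $\overline{E_1}$ is a non-zero polynomial of degree at most $(p-1)/2$ on $C$. Hence $\delta=-\mu$ at no fewer than $(p+1)/2$ points of $x_0+C$.

Translating by $t$, we see in the same way that a coset of $C$ on which $\delta$ takes the value $\mu$ contains at least $(p+1)/2$ points with this value. Suppose that $\mu>0$. Then $\delta<\mu$ on all of $x_0+C$, and
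\[
\sum_{y\in C}\delta(x_0+y)<-\tfrac{p+1}2\mu+\tfrac{p-1}2\mu=-\mu .
\]
By \eqref{E:phi} the left hand side is a value of the function $\delta$ attached to $(\fp^{-1}L,\pi t)$. This contradicts the choice of $(L,t)$.

So $\mu=0$, and every $\varphi_L$ is invariant under translation by points of order two. Now \eqref{E:phi} with $L'=\frac12L$ gives $\varphi_L(2x)=8\varphi_L(x)+\text{constant}$. Comparing oscillations shows that $\varphi_L$ is constant.
\end{proof}

\subsection{Proof of Theorem \ref{T:rec}}

Choose $k_0$ such that $\eta^{k_0}\equiv1$ modulo $2\fm$. Let $\fp$ be a prime of degree one that is inert in the Galois closure $\widetilde K$ of $K$, so that $p\cO_K=\fp\fp'$ with $\fp'$ of degree two. We exclude the finitely many $p$ that divide $2\N(\fm)$ or the discriminant of the minimal polynomial of $\eta^{k_0}$. Then $\eta^{k_0}\bmod\fp'$ does not lie in $\mathbf F_p$, so $\eta^{k_0(p-1)}\not\equiv1$ modulo $\fp'$. Hence $\eta^k$ is admissible whenever $k$ divides $k_0(p-1)$ and $\eta^k\equiv1$ modulo $\fp$. We claim that
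\begin{equation}\label{E:frob}
v(u(\fb))=0\qquad\text{and}\qquad\overline{u(\fb\fp)}=\overline{u(\fb)}^{\,p}.
\end{equation}

We may take $\fb=\cO_K$ and, by additivity, $D=[x_1]+[x_2]-[x_1+x_2]-[0]$. Apply Proposition \ref{P:unit} to $\eta^{k_0(p-1)}$. It allows us to choose a $D$-cocycle $J$ with $v(E_k)=0$ for all $k$ dividing $2k_0(p-1)$, which gives the first assertion. Let $\eta^k$ be admissible as above, and apply Lemma \ref{L:poly} for $\eta^k$ to both $J$ and $1/J$. On a coset of $C$ we find two polynomials of degree at most $(p-1)/2$ whose product equals $1$ at $p$ points. They must be constant. So
\begin{equation}\label{E:cong}
\overline{E_k(x+y)}=\overline{E_k(x)}\qquad(x\in\Fix(\eta^k),\ y\in C).
\end{equation}

By Lemma \ref{L:dist}, $u(\fp)$ is the pairing of $D$ with the sum of the translates of $D'$ by $C$. Let $O$ be an orbit of length $k_1$ in the support of $D'$. Let $k$ be the least common multiple of $k_1$ and the order of $\eta$ modulo $\fp$. Then $O+C$ consists of $O$ and of $k_1(p-1)/k$ orbits of length $k$. By \eqref{E:cong}, each of the latter has multiplier congruent to $E(O)^{k/k_1}$. The total contribution is congruent to $E(O)^p$, which proves \eqref{E:frob}.

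A transcendental number has non-zero valuation for some choice of $v$. So the $u(\fb)$ are algebraic. By invariance under scaling, $u(\fb)$ depends only on the narrow ray class of $\fb$ modulo $\fm$. Let $H/K$ be a finite Galois extension containing these finitely many numbers, $K(\fm)$ and $\widetilde K$. Let $g\in\Gal(H/K)$ be non-trivial on $\widetilde K$, and let $\sigma_{\mathfrak c}$ be its restriction to $K(\fm)$. By Chebotarev's theorem, $g$ is the Frobenius element of infinitely many primes of $H$ lying over primes $\fp$ as above. By \eqref{E:frob}, all but finitely many of these divide $g\,u(\fb)-u(\fb\mathfrak c)$, which is therefore zero. Such elements $g$ generate $\Gal(H/K)$, so the formula holds for every $g$. \qed

\subsection{An Euler system}\label{S:ES}

Fix $\fa$ as in \S\ref{S:BCG}, and $\beta\in\cO_K$ with $\beta_\R>0$ and $\beta\equiv1$ modulo $\eta_0-1$. Put $m=1+|\N_{K/\Q}(\eta_0-1)|$. Let $\ff$ be an integral ideal prime to $\beta\N(\fa)$. For $y\in\cO_K/\ff$ let $O(y)$ be the $U$-orbit of $y$, regarded as a divisor on $K/\ff$, and put
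\[
Z(y)=m\,O(y)-m\,O(-y)-O(\beta y)+O(-\beta y).
\]
The sum of the points of $O(y)$ is killed by $\eta_0-1$, hence by $m-\beta$. So $Z(y)$ is principal, and we can define
\[
u_\ff=\langle2\Delta_\fa,Z(1)\rangle_{\ff,\eta_0}.
\]
When Proposition \ref{P:BCG} applies, $u_\ff$ is a root of unity times
\[
\big(\mathbf\Gamma_{\fa,h}(\ff)^m/\mathbf\Gamma_{\fa,h'}(\ff\beta^{-1})\big)^{\pm4}
\]
for any admissible choices of $h$ and $h'$ in the sense of \cite{BCG}. Otherwise $Z(1)=0$ and $u_\ff=1$.

\begin{theorem}\label{T:ES}
The number $u_\ff$ is a unit in $K(\ff)$. For a prime $\fq\nmid\beta\N(\fa)$ we have
\begin{equation}\label{E:norm}
\N_{K(\ff\fq)/K(\ff)}(u_{\ff\fq})=
\begin{cases}u_\ff&\text{if }\fq\mid\ff,\\ u_\ff^{1-\sigma_\fq^{-1}}&\text{if }\fq\nmid\ff.\end{cases}
\end{equation}
For every odd character $\theta$ of $\Gal(K(\ff)/K)$ we have
\begin{equation}\label{E:reg}
\sum_g\theta(g)^{-1}\log|g\,u_\ff|=\pm2\big(\theta(\sigma_\fa)-\N(\fa)\big)\big(m-\theta(\sigma_\beta)\big)L'_\ff(\theta^{-1},0),
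\end{equation}
where $L_\ff$ has no Euler factors at the primes dividing $\ff$ and the sign is independent of all the data.
\end{theorem}

\begin{proof}
Let $d$ be the order of $\eta_0$ modulo $\fa$. Then $2\Delta_\fa$ is the trace, from $\eta_0^d$ to $\eta_0$, of the principal divisor $\sum_t([t]+[-t]-2[0])$, where $t$ runs over representatives of the non-zero $U$-orbits in $\fa^{-1}L/L$. By Lemma \ref{L:dist}, the conclusion of Theorem \ref{T:rec} thus holds for $D=2\Delta_\fa$ and $\eta=\eta_0$. So for $\fb$ prime to $\fa\ff$, the conjugate $\sigma_\fb u_\ff$ is the same pairing formed on $K/\ff\fb^{-1}$. As $\Delta_\fa$ is compatible with all scalings, this only depends on the narrow class of $\fb$ modulo $\ff$. Hence $u_\ff\in K(\ff)$, and \eqref{E:reg} follows from Proposition \ref{P:BCG} and \eqref{E:KLF}. For $y$ prime to $\fa\ff$ with $y_\R>0$ we also get
\begin{equation}\label{E:y}
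\sigma_{(y)}u_\ff=\langle2\Delta_\fa,Z(y)\rangle_{\ff,\eta_0}.
\end{equation}

Next apply Lemma \ref{L:dist} to $\pi:K/\ff\fq\to K/\ff$. We have $\pi^*Z(1)=\sum_yZ(y)$, where $y$ runs over representatives of the $U$-orbits in $\cO_K/\ff\fq$ that contain an element congruent to $1$ modulo $\ff$. The orbits of invertible elements correspond to $\Gal(K(\ff\fq)/K(\ff))$, and by \eqref{E:y} they contribute the norm of $u_{\ff\fq}$. If $\fq\nmid\ff$ there is one more orbit, with $y\in\fq$. Its divisor $Z(y)$ is killed by $\ff$ and has image $Z(1)$ under $\pi$, so by Theorem \ref{T:rec} it contributes $\sigma_\fq^{-1}u_\ff$. This proves \eqref{E:norm}.

Finally let $w$ be a finite place of $K(\ff)$ over a prime $\fp$, and let $\alpha\in K$ generate a positive power of $\fp$. By \eqref{E:y} with $y\equiv-1$, some $\tau\in\Gal(K(\ff)/K)$ inverts $u_\ff$. For a large prime $\ell$, the field $K(\mu_\ell,\eta_0^{1/\ell},\alpha^{1/\ell})$ has degree $(\ell-1)\ell^2$ over $K$ and is linearly disjoint from $K(\ff)$. So there is a prime $\fq$ with $\sigma_\fq=\tau$ and $\N(\fq)\equiv1$ modulo $\ell$, modulo which $\eta_0$ is an $\ell$-th power and $\alpha$ is not. Then $\fp$ is inert in a subextension of $K(\fq)/K$ of degree $\ell$. Hence $\ell$ divides the residue degree of $w$ in $K(\ff\fq)$. By \eqref{E:norm}, $u_\ff^2$ is a norm from this field, so $\ell$ divides $2w(u_\ff)$. As $\ell$ is arbitrarily large, $w(u_\ff)=0$.
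\end{proof}

\section{Proof of the main conjecture}

We return to the notation of the introduction and omit $\cO_{K,\Sigma}$ from the notation for global cohomology. Since $p$ is odd, $R\Gamma(\bT)$ is a perfect complex in degrees $[0,2]$ whose formation commutes with base change \cite[Proposition 1.6.5]{FK}. In particular, for a prime ideal $\fP$ of $\Lambda$, a class in $H^1(\bT/\fP)$ that vanishes at a Zariski dense set of characters of $\Lambda/\fP$ is torsion over $\Lambda/\fP$. We say that $\theta$ has a \emph{trivial zero} at a prime in $\Sigma$ if it is trivial on its decomposition group.

\subsection{The zeta element}

Let $\ff_0$ be $p$ times the finite part of the conductor of $\chi$, and choose $\fa$ and $\beta$ with $\beta\N(\fa)$ prime to $\ff_0$. The units $u_{\ff_0p^n}$ are compatible under norms. By Kummer theory and Shapiro's lemma they define a class $\bc\in\bH^1$, whose value at $\theta$ of finite order is $\sum_g\theta(g)^{-1}g\,u_{\ff_0p^n}$ for $n$ large. By \eqref{E:reg},
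\begin{equation}\label{E:interp}
\reg\bc(\theta)=\nu(\theta)L'_\Sigma(\theta^{-1},0),\qquad\nu=\pm2\big(\Psi(\sigma_\fa)-\N(\fa)\big)\big(m-\Psi(\sigma_\beta)\big).
\end{equation}
Here $\nu(\theta)\ne0$, because $\N(\fa)$ and $m$ exceed $1$. The $L$-value is non-zero exactly when $\theta$ has no trivial zero. Such characters are Zariski dense, so $\bc$ is not torsion.

\begin{lemma}\label{L:nu}
Let $\fP\subset\Lambda$ be a prime of height one. Then $H^0(\bT/\fP)=0$, and $\nu\notin\fP$ for some choice of $\fa$ and $\beta$.
\end{lemma}

\begin{proof}
The ring $\Lambda/\fP$ has dimension two, so it is not finite over $\cO$. Hence $\Psi$ is not congruent to the cyclotomic character modulo $\fP$. This gives the first assertion and, by Chebotarev's theorem, the choice of $\fa$. If $\Psi(\sigma_\beta)\equiv m$ for all $\beta$, including $\beta=1$, then $\Psi(\sigma_\beta)\equiv1$ for all $\beta$. An open subgroup of $G$ would then be trivial in $\Lambda/\fP$, which is impossible for the same reason.
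\end{proof}

The first assertion shows that $\bH^1$ is torsion-free. For odd $\theta$ of finite order, Dirichlet's unit theorem shows that the $\theta$-eigenspace of $\cO_F^\times\otimes\C$ is a line on which $\reg$ is injective. It follows that
\[
\bz=\bc/\nu\in\bH^1\otimes\mathrm{Frac}(\Lambda)
\]
is independent of $\fa$ and $\beta$, and is characterised by the interpolation property in Theorem A.

\subsection{A divisibility}

We use the following case of Rubin's theorem \cite[Theorems 2.3.2 and 2.3.3]{Ru00}. Let $T$ be a representation of $G_K$ of rank one over $\cO$. Suppose given an Euler system for $T$ over $K_\infty$ whose limit class $\bc$ is not $\Lambda$-torsion. Then the Pontryagin dual $X_\infty$ of the strict Selmer group of $\mathrm{Hom}(T,\mu_{p^\infty})$ over $K_\infty$ is torsion, and its characteristic ideal divides the image of $\bc$ under every $\Lambda$-linear form. The hypothesis $\mathrm{Hyp}(K_\infty,T)$ of \cite{Ru00} holds for every $T$ of rank one, with $\tau=1$, and the additional restriction made there for $\Z_p$-extensions does not arise since $G\simeq\Z_p^2$.

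\begin{proposition}\label{P:div}
The module $\bH^2$ is torsion, $\bH^1$ has rank one, and $\bz$ belongs to $\ch_\Lambda(\bH^2)\cdot\widetilde\bH^1$.
\end{proposition}

\begin{proof}
By \eqref{E:norm} the $u_\ff$ with $\ff_0\mid\ff$ form an Euler system for $\Z_p(1)$. Its twist by $\chi^{-1}$ \cite[\S2.4]{Ru00} has limit class $\bc$. Let $\bH^2_0$ be the kernel of the map from $\bH^2$ to $\bigoplus_{\fq\in\Sigma}H^2(K_\fq,\bT)$. By Poitou--Tate duality it is a quotient of $X_\infty$. By local duality,
\[
H^2(K_\fq,\bT)=\Lambda/(\Psi(g)-1:g\in G_{K_\fq})
\]
for finite $\fq$, and this is torsion. So $\bH^2$ is torsion. The global Euler characteristic of $\bT$ is $-1$, since $\chi$ is odd, so $\bH^1$ has rank one.

Fix a prime $\fP$ of height one, and choose $\nu\notin\fP$. We must show that the order of $\bc$ at $\fP$ is at least the length of $\bH^2_\fP$. This follows from Rubin's theorem, unless $\Psi\equiv1$ modulo $\fP$ on $G_{K_\fp}$ for some finite $\fp\in\Sigma$. Assume that this happens.

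The image of $G_{K_\fp}$ in $G$ is infinite, so $p\notin\fP$. Then $\fp$ divides $p$, since $\Psi=\chi\ne1$ on inertia at the other primes of $\Sigma$. The map $(\cO_K\otimes\Z_p)^\times/\overline U\to G$ has finite kernel and cokernel, and no conjugate of $\eta_0$ has zero $p$-adic logarithm. So the inertia groups at any set of primes above $p$ of total local degree at least two generate an open subgroup of $G$. Since $\Lambda/\fP$ has dimension two, it follows that $K_\fp=\Q_p$ and that $\fp$ is the only prime of $\Sigma$ with the above property. Moreover some member of a basis of $G$ is a root of unity modulo $\fP$. The characters $\theta$ of finite order are therefore Zariski dense on $\Lambda/\fP$, and almost all of them have a trivial zero at $\fp$ only.

For all these $\theta$ we have $\bc(\theta)=0$, by \eqref{E:interp}. As $\bH^1/\fP\bH^1$ injects into $H^1(\bT/\fP)$, the order of $\bc$ at $\fP$ is at least one.

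It remains to see that $\bH^2_\fP$ has length at most one. Choose such a $\theta$ with a trivial zero at $\fp$ only, and let $\fn\supset\fP$ be the corresponding prime of $\Lambda$. Since class groups are finite, $H^2(V_\theta)=H^2(K_\fp,V_\theta)$ is a line. So $\bH^2_\fn\simeq\Lambda_\fn/I$ for some ideal $I$. Deform $\theta$ to first order in the cyclotomic direction. The connecting map $H^1(V_\theta)\to H^2(V_\theta)$ is the cup product with the logarithm of the cyclotomic character. By local class field theory it sends $\sum\theta(g)^{-1}g\,u$, for $u\in\cO_F^\times$, to
\[
\pm\sum_g\theta(g)^{-1}\log_p(g\,u),
\]
computed in an embedding $F\subset\Q_p$ above $\fp$. By the Baker--Brumer theorem \cite{Br}, $p$-adic logarithms of algebraic numbers that are independent over $\Q$ are independent over $\overline\Q$. So the connecting map is non-zero, and the deformation has an $H^2$ of length one. Hence $I\not\subset\fn^2\Lambda_\fn$, and so $I\not\subset\fP^2\Lambda_\fn$.
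\end{proof}

\subsection{The class number formula}

The invertible module $\det_\Lambda^{-1}R\Gamma(\bT)$ embeds in $\bH^1\otimes\mathrm{Frac}(\Lambda)$ with image $\ch_\Lambda(\bH^2)\widetilde\bH^1$, as one checks at primes of height one. Let $\mathbf d$ be a generator. Proposition \ref{P:div} says that
\[
\bz=\varrho_\chi\,\mathbf d\qquad\text{with }\varrho_\chi\in\Lambda .
\]
To prove Theorem A we must show that $\varrho_\chi$ is a unit. As $\Lambda$ is local, it is enough to do so at one character. We use the class number argument in the form given in \cite{HK}. Below $v_p$ is the $p$-adic valuation on $\C\simeq\overline\Q_p$.

Choose $\theta=\chi\psi$ of finite order without trivial zero. Let $F/K$ be the cyclic extension that it cuts out, with group $G_F$. The complex $R\Gamma(\cO_{F,\Sigma},\Z_p(1))$ is perfect over $\Z_p[G_F]$. Its $H^1$ is $\cO_{F,\Sigma}^\times\otimes\Z_p$. Its $H^2$ is an extension of the group of degree zero $\Z_p$-divisors on the finite places above $\Sigma$ by $\mathrm{Cl}(\cO_{F,\Sigma})\otimes\Z_p$. The free $\Z_p$-module $Y_F$ on the archimedean places of $F$ is projective over $\Z_p[G_F]$, because $p$ is odd. The Dirichlet regulator therefore identifies
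\[
{\det}^{-1}R\Gamma(\cO_{F,\Sigma},\Z_p(1))\otimes{\det}^{-1}Y_F
\]
with $\Z_p[G_F]\cdot\mathcal R$ for some $\mathcal R\in\C[G_F]^\times$. For a character $\xi$ of $G_F$ put
\[
\epsilon(\xi)=v_p\big(L^*_\Sigma(\xi^{-1},0)/\xi(\mathcal R)\big),
\]
where $L^*_\Sigma$ denotes the leading Taylor coefficient.

This construction is compatible with passing to an intermediate field $F'$, and with taking determinants over $\Z_p$ instead of the group ring. So the product of the $\xi(\mathcal R)$ over the characters of $\Gal(F'/K)$ equals $h_{F',\Sigma}R_{F',\Sigma}/w_{F'}$ up to a $p$-adic unit. By the class number formula, the sum of the $\epsilon(\xi)$ over these characters is zero. M\"obius inversion over the fields $F'$ gives
\begin{equation}\label{E:cnf}
\sum_{\xi\ \mathrm{faithful}}\epsilon(\xi)=0 .
\end{equation}

Every faithful $\xi$ is odd, has no trivial zero, and gives rise to the same set $\Sigma$ as $\chi$. The specialisation of $Y_F$ at $\xi$ is generated by the place defined by $F\subset\C$. So $\xi(\mathcal R)$ is a unit times the value of $\reg$ on a generator of $\det^{-1}R\Gamma(T_\xi)\subset H^1(V_\xi)$. Applying Proposition \ref{P:div} with $\xi$ in place of $\chi$, we find
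\[
\epsilon(\xi)=v_p(\varrho_\xi(\xi))\ge0 .
\]
By \eqref{E:cnf} all these numbers vanish. In particular $v_p(\varrho_\chi(\theta))=\epsilon(\theta)=0$. This proves Theorem A. \qed

\begin{proof}[Proof of Corollary B]
We have shown that $\bz$ generates $\det_\Lambda^{-1}R\Gamma(\bT)$. Let $\fn$ be the prime of $\Lambda$ attached to $\theta$. Since $H^0(V_\theta)=0$, the localisation of $R\Gamma(\bT)$ at $\fn$ is represented by a map $\Lambda_\fn^{k+1}\to\Lambda_\fn^k$ in degrees $1$ and $2$. Its kernel $\bH^1_\fn$ is reflexive, and $\bz$ is a unit times the vector of signed maximal minors. Thus $\bz(\theta)\ne0$ exactly when $H^2(V_\theta)=0$. In that case $\bz(\theta)$ generates $\det_\cO^{-1}R\Gamma(T_\theta)$ by base change, and this is the index formula.
\end{proof}

\noindent{\it Remark.} The module $\bH^2$ vanishes at the generic point of the cyclotomic line, since that line contains characters of finite order without trivial zero. The same base change shows that the image of $\bz$ generates the determinant of the cohomology over the cyclotomic $\Z_p$-extension of $K$. So the cyclotomic main conjecture holds for every odd $\chi$ as well.

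\end{document}
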